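# Two-dimensional dilute Bose gas: Density expansions to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground state of a dilute two-dimensional (2D) Bose gas with a repulsive short-range interaction is considered in the thermodynamic limit. The energy per particle is proved to have a complete asymptotic expansion $(2\pi\hbar^2n/m)(u+u^2/2+c_3u^3+\cdots)$ in integer powers of the parameter $u$ of Cherny and Shanenko, with coefficients independent of the potential. Only two terms had been proved before. The coefficient $c_3$ is obtained as an explicit integral, which confirms the prediction of perturbation theory. Complete expansions follow for the chemical potential and for the kinetic and interaction energies. Bose-Einstein condensation is not assumed.

---

Planar Bose gases are now prepared with cold atoms, and their equation of state is measured [1]. Calculating it is delicate even at low density. Long-range order is absent at positive temperature [2], and at zero temperature the usual expansions take either a condensate or small fluctuations for granted. High orders also matter, because the small parameter decreases only logarithmically with $na^2$, where $n$ is the density and $a$ the scattering length. Cherny and Shanenko [3] proposed to expand in the small root $u$ of

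$$1/u+\ln u=-\ln(\pi na^2)-2\gamma,\tag{1}$$

with $\gamma$ the Euler constant. We show that at zero temperature this parameter works to every order.

The leading term of the energy was found by Schick [4] and proved by Lieb and Yngvason [5]. The second term, obtained in Refs. [3,6], was proved by Fournais, Girardot, Junge, Morin and Olivieri [7]. In the normalization of Eq. (3) below, their errors are $O(u^{2+\eta})$, for some $\eta>0$, in the lower bound and $O(u^3|\ln u|)$ in the upper bound. The third term was calculated by Mora and Castin [8], who assumed a condensate, and by Pastukhov [9] in hydrodynamic perturbation theory. We know of no proof of that term (see Ref. [10] for a recent account) and of no result beyond it. Expansions to all orders have been proved in the mean-field regime [11], where the excitation spectrum has a gap.

We put $\hbar^2/2m=1$, so that

$$H=-\sum_i\Delta_i+\sum_{i<j}V(x_i-x_j).\tag{2}$$

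The potential is radial, nonnegative and nonzero, and it vanishes for $r>R_0$. A hard core is allowed. The regular radial solution $\varphi^{(0)}$ of $(-2\Delta+V)\varphi^{(0)}=0$ is normalized to equal $\ln(r/a)$ for $r>R_0$. The energy per particle $\varepsilon(n)$ in the thermodynamic limit does not depend on the boundary conditions, and $n\varepsilon(n)$ is convex [12].

Our main result is the following. *There are universal numbers $c_k$ such that, for every $M$,*

$$\Phi\equiv\frac{\varepsilon}{4\pi n}=\sum_{k=1}^{M}c_ku^k+O(u^{M+1})\qquad(u\to0).\tag{3}$$

*The error is uniform over all potentials with $nR_0^2\le u^{D_M}$, where $D_M$ depends only on $M$. The first three coefficients are given by Eqs. (20) and (21).* For a fixed potential the condition on $R_0$ holds automatically at low density. Equation (3) also holds for a fixed potential with a tail $O(r^{-2-\eta})$, $\eta>0$ (Appendix A).

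The proof has four steps. First, the gas is replaced by one with a soft potential on a finite torus; softening the potential goes back to Dyson [13] and is used in Refs. [5,7]. Second, we construct a function $e^{-W}$ of the Bogoliubov-Zubarev-Feenberg form [14], whose local energy is nearly constant wherever the smoothed density is nearly uniform. Third, we show that only such configurations matter for the energy. Fourth, we pass from the soft coupling to $u$.

Fix a smooth radial $h\ge0$ supported in the unit disc, with $\int h=1$ and $\hat h\ge0$. Put $h_b(x)=b^{-2}h(x/b)$. The auxiliary gas lives on a torus of side $L$ and has

$$v=\lambda h_b,\qquad n=1/\lambda,\qquad N=nL^2.\tag{4}$$

Its ground state energy is denoted by $E$. Here $\lambda\to0$, while $b$ and $1/L$ lie between $\lambda^D$ and some fixed higher power of $\lambda$. Constants may depend on $h$, $M$ and these exponents. The sign $\lesssim$ hides a constant, and $\tilde O$ hides a constant times a power of $|\ln\lambda|$.

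The ratio $\Phi$ is scale invariant, so the original gas may be rescaled to the density $1/\lambda$. Suppose that it then has the same scattering length as $v$, and that $R_0\le b$. Appendix A shows that, for $D$ large enough,

$$\varepsilon=E/N+O(\lambda^{M+2}).\tag{5}$$

Let $\rho=\lambda\sum_i\delta_{x_i}$ and $\sigma=\rho-1$. For smooth translation-invariant kernels define

$$I_m(K)=\int K(x_1,\dots,x_m):\!\sigma(dx_1)\cdots\sigma(dx_m)\!:,\qquad W=n\sum_{m\ge2,\,k\ge0}\lambda^kI_m(K_{mk}).\tag{6}$$

The colons mean that each $\sigma$ is expanded as $\rho-1$ and that terms containing the same particle twice are dropped. The sum will be finite and the $K_{mk}$ symmetric. The local energy $E_{\rm loc}=e^WHe^{-W}$ satisfies

$$\lambda E_{\rm loc}=\tfrac12L^2+\tfrac12I_2(h_b)+\sum\lambda^kI_m(\Delta K_{mk})-\lambda\sum_i|\nabla_iW|^2 .\tag{7}$$

The last term is expanded by the product rule familiar for Poisson integrals [15],

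$$n\sum_i\nabla_iI_m(K)\cdot\nabla_iI_{m'}(K')=mm'\sum_c c!\binom{m-1}{c}\binom{m'-1}{c}\lambda^c\int\nabla_1K\cdot\nabla_1K':\!\rho^{c+1}\sigma^{m+m'-2-2c}\!:.\tag{8}$$

This identity sorts the terms by the number $c$ of particles other than $i$ common to both factors. The kernels share $x_1$ and $c$ further variables, which are integrated against $\rho$.

Substitute $\rho=1+\sigma$ in Eq. (8), and let $j$ be the number of shared variables that keep a factor $\sigma$. Assign to $\lambda^kI_m$ the *degree* $m+2k-2$. The degree of each resulting term is then $j$ plus the degrees of the two factors.

We cancel the nonconstant terms of Eq. (7) degree by degree. At degree zero take $K_{20}=w(x_1-x_2)/2$, with $\hat w(0)=0$ and, for $p\ne0$,

$$\hat w=\frac{\hat h_b}{\omega+p^2},\qquad \omega=p^2(1+2\hat w)=\sqrt{p^4+2p^2\hat h_b}.\tag{9}$$

This solves $\hat h_b/2=p^2(\hat w+\hat w^2)$.

For any other $(m,k)$ with $m\ge2$, the kernel multiplying $\lambda^kI_m$ in Eq. (7) is $Q_{mk}-\Omega K_{mk}$, where $\Omega=\omega(p_1)+\dots+\omega(p_m)$. The operator $\Omega$ collects the Laplacian and the product with $K_{20}$ at $c=j=0$. The symmetrized remainder $Q_{mk}$ involves only kernels of lower degree, or of equal degree and smaller $k$. We may therefore define recursively

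$$K_{mk}=\int_0^\infty e^{-t\Omega}(Q_{mk}-\bar Q_{mk})\,dt,\tag{10}$$

where the bar denotes the mean value. Terms with $m=1$ vanish, since their kernels are constant and $\int\sigma=0$. Terms with $m=0$ are numbers, which we write as $L^2e_k\lambda^k$. The $e_k$ depend on $b$ and $L$ but not on $\lambda$.

Put $P_t=e^{t\Delta}$ and $P=P_{\ell^2}$, where $\ell$ divides $L$ and is comparable to $\lambda^{1/150}$. Consider the set of configurations

$$\mathcal G=\{\|P\sigma\|_\infty\le\ell\}.\tag{11}$$

Appendix B shows that $e_k=\tilde O(1)$. It also shows that, if the recursion is stopped at a sufficiently high fixed degree, then everywhere on $\mathcal G$

$$E_{\rm loc}/N=\tfrac12+\sum_{k=1}^Me_k\lambda^k+\tilde O(\lambda^{M+1}).\tag{12}$$

Appendices C and D prove, respectively, the two inequalities

$$\inf_{\mathcal G}E_{\rm loc}-1\le E\le\sup_{\mathcal G}E_{\rm loc}+3.\tag{13}$$

By Eq. (5), $\varepsilon$ is therefore given by the right-hand side of Eq. (12).

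To express $\lambda$ through $u$, let $G(x)=-\ln(|x|/r_0)/2\pi$ with $r_0^2=8e^{-2\gamma-1}$. Solve $f=1-\frac12G*(vf)$ by iteration, which converges when $|\lambda\ln b|$ is small. Then

$$T\equiv\int vf=\lambda-\tfrac12X\lambda^2+\tfrac14X_2\lambda^3+\cdots,\qquad X=\int h_b\,(G*h_b),\quad X_2=\int h_b\,(G*h_b)^2 .\tag{14}$$

For $r>b$ one has $f=1+(T/4\pi)\ln(r/r_0)$, so $\ln(r_0/a)=4\pi/T$. Equation (1) becomes

$$1/u+\ln(8\pi u/\lambda)=1+8\pi/T.\tag{15}$$

By the implicit function theorem, $\lambda/8\pi u$ is analytic in $u$ and close to 1 in a disc of radius ${\rm const}/|\ln b|$. Its Taylor coefficients are thus bounded by powers of $|\ln b|$.

Now keep $b$ and $L$ fixed, as powers of $2^i$, on each interval $2^{-i-2}\le u\le2^{-i}$. Rounding $N$ to an integer changes $\ln na^2$ by $O(L^{-2})$, which is negligible. On this interval Eqs. (5), (12), (13) and (15) give

$$\Phi=\Pi_i(u)+O(u^{M+1}|\ln u|^C),$$

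where $\Pi_i$ is a polynomial of degree $M$ that does not depend on $V$.

Apply this to hard discs, for which $\Phi$ is a function of $u$ alone. On the overlap of consecutive intervals it gives $\Pi_i-\Pi_{i+1}=O(2^{-i(M+1)}i^C)$. All norms on polynomials of degree $M$ are equivalent, so the coefficients of $u^k$ in the two polynomials differ by $O(2^{-i(M+1-k)}i^C)$. They converge at this rate to limits $c_k$. This proves Eq. (3) with an extra factor $|\ln u|^C$ in the error. Asymptotic coefficients are unique, so the same statement for $M+1$ removes that factor.

Let us calculate the first three coefficients. Put $S=p^2/\omega$ and $d=1-S=2S\hat w=2p^2\hat w/\omega$, with $d(0)=0$. A subscript $i$ now indicates the argument $p_i$. The sign $\iint$ denotes $L^{-4}$ times the sum over $p_1+p_2+p_3=0$. Degrees zero and one give

$$e_1=-L^{-2}\sum_pp^2\hat w^2,\qquad \hat K_{30}=\frac{F}{3\Omega},\qquad F=\sum_{i<j}p_i\cdot p_j\,\hat w_i\hat w_j.\tag{16}$$

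At degree two, apply to Eq. (7) the linear functional that pairs the variables of each kernel in all possible ways, with the weight $-\lambda d(x-y)$ for each pair. Since $\omega d=2p^2\hat w$, it annihilates the sum of the Laplacian and the products with $K_{20}$ at $j=0$. The kernels of degree two therefore drop out. There remain $(K_{20},K_{20})$ with $j=2$, $(K_{20},K_{30})$ with $j=1$, and $(K_{30},K_{30})$ with $j=0$. In this order they give

$$e_2=\iint\Big[-p_1\!\cdot\!p_2\,\hat w_1\hat w_2d_3+\frac{4F}{\Omega}\big(p_1^2\hat w_1-p_1\!\cdot\!p_2\,\hat w_2S_2\big)d_3-\frac{2F^2}{3\Omega}S_1S_2S_3\Big].\tag{17}$$

After symmetrization the middle term is $F(d_1d_2+d_1d_3+d_2d_3-d_1d_2d_3)/3$. Together with the first term it gives $p_1\cdot p_2\,\hat w_1\hat w_2(d_1d_2-S_1S_2d_3)$, and the part with $d_1d_2$ is odd in $p_1$. Hence

$$e_2=\iint\Big[\frac18p_1^2d_1d_2d_3-\frac{2F^2}{3\Omega}S_1S_2S_3\Big].\tag{18}$$

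The summands in $e_1$ and $e_2$ are bounded and decay rapidly beyond $1/b$. Their derivatives are bounded by powers of $1/b$ and $1/|p_i|$. If $L$ is a high enough power of $1/b$, the sums may thus be replaced by integrals with an error $O(b)$.

Let $p_0^2=\exp(1)/2$. Subtract $\hat h_b^2/4(p^2+p_0^2)$ from $p^2\hat w^2$, and subtract $\hat h_b/(p^2+p_0^2)$ from $d$. Both differences are $O((1+p)^{-4})$ uniformly in $b$. At $b=0$, the substitution $1+p^2=\cosh\theta$ shows that their integrals over $d^2p/(2\pi)^2$ are $1/32\pi$ and $0$.

The Fourier transform of $1/(p^2+p_0^2)$ is $G(x)+O(x^2\ln|x|)$, which explains the choice of $r_0$. In particular $d(x)=G*h_b(x)+O(b)$ for $|x|\le b$. Writing $p^2d=\hat h_b+(p^2d-\hat h_b)$ in Eq. (18), we find

$$e_1=-\frac X4-\frac1{32\pi}+O(b),\qquad e_2=\frac{X_2}{8}+\mathcal I+o(1),\tag{19}$$

where

$$\mathcal I=\int\frac{d^2p_1\,d^2p_2}{(2\pi)^4}\Big[\frac18(p_1^2d_1-1)d_2d_3-\frac{2F^2S_1S_2S_3}{3(\omega_1+\omega_2+\omega_3)}\Big].\tag{20}$$

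In Eq. (20), $p_3=-p_1-p_2$, $\omega=\sqrt{p^4+2p^2}$ and $\hat w=1/(\omega+p^2)$.

The limit is justified by dominated convergence. Both $d$ and $p^2d-\hat h_b$ are $O((1+p)^{-2})$, which lies in $L^{3/2}$, so Young's inequality controls the first term. The second is bounded by a constant times $\sum_{i<j}(1+p_i)^{-2}(1+p_j)^{-2}(p_i+p_j)^{-1}$, which is integrable.

Equations (14) and (19) give $8\pi\Phi=T-\lambda^2/16\pi+2\mathcal I\lambda^3+\cdots$. Equation (15) gives

$$\lambda/8\pi=u+(1+4\pi X)u^2+\cdots,\qquad T/8\pi=u+u^2+(2+4\pi X)u^3+\cdots .$$

The divergent quantity $X$ cancels, and

$$\varepsilon=4\pi n\Big[u+\frac{u^2}{2}+c_3u^3+O(u^4)\Big],\qquad c_3=1+128\pi^2\mathcal I.\tag{21}$$

After the substitution $p=\sqrt2k$, the number $128\pi^2\mathcal I$ is the integral in Eq. (20) of Ref. [9], reported there as $-2.54$. Thus $c_3\approx-1.54$. The Legendre transform of the grand potential of Ref. [8] gives $c_3\approx-1.548$. We have not repeated these quadratures.

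The expansion (3) may be differentiated. If a convex or concave function is within $\eta$ of a function with bounded second derivative, difference quotients show that the first derivatives agree to $O(\sqrt\eta)$. Here $\eta$ is an arbitrary power of $u$. Since $du/d\ln na^2=u^2/(1-u)$, the derivatives involve the series

$$\mathcal C(u)=\frac{u^2}{1-u}\sum_kkc_ku^{k-1}=u^2+2u^3+(2+3c_3)u^4+\cdots.\tag{22}$$

Convexity of $n\varepsilon$ gives the chemical potential to all orders,

$$\mu=4\pi n(2\Phi+\mathcal C)=8\pi n\,[u+u^2+(1+c_3)u^3+\cdots].\tag{23}$$

Next fix $V$ of finite range. Let $Y$ be radial, with $|Y|\le V$ and $Y=0$ on a hard core. The energy for $V+sY$ is concave in $s$. Its scattering length is smooth for $|s|<1$, and $d\ln a^2/ds=\int Y[\varphi^{(0)}]^2/2\pi$ at $s=0$ by the variational theorem of Ref. [3].

Let $g$ be the pair distribution function. Every thermodynamic limit point of $\frac n2\int Yg$ lies between the one-sided derivatives of the energy in $s$. Hence, to all orders,

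$$\int Yg\,d^2r=4\,\mathcal C(u)\int Y[\varphi^{(0)}]^2\,d^2r.\tag{24}$$

Take $Y=V$ outside the core and put $\alpha=\int Y[\varphi^{(0)}]^2/2\pi$. The interaction and kinetic energies per particle are then

$$\varepsilon_{\rm int}=4\pi n\alpha\,[u^2+2u^3+(2+3c_3)u^4+\cdots],\tag{25}$$

$$\varepsilon_{\rm kin}=4\pi n\,[u+(\tfrac12-\alpha)u^2+(c_3-2\alpha)u^3+\cdots].\tag{26}$$

The first two terms of Eqs. (23)-(26) were derived in Ref. [3] under the assumption of a condensate.

Let us discuss the form of Eq. (3). It excludes fractional powers of $u$ and factors $\ln u$ at every order, although the excitations are gapless. All powers of $\ln|\ln na^2|$ in the equation of state therefore come from Eq. (1). The shape of the potential affects $\Phi$ by less than any power of $u$. It enters the division into kinetic and interaction energies only through $\alpha$. Nothing is claimed about the convergence of the series or about the condensate depletion.

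In conclusion, the energy of the dilute 2D Bose gas has been proved to possess the complete universal expansion (3), with the third coefficient (21). Higher coefficients are limits of the recursion (10) and have not been evaluated. Complete expansions follow for the chemical potential (23), the short-range pair distribution (24), and the interaction (25) and kinetic (26) energies.

## APPENDIX A

Here Eq. (5) is proved. The density $n$ is large and $\ln(1/a)$ is comparable to $n$, as for the gas (4). We use the leading-order bounds of Refs. [5,7]: if $n'R_0^2$ is small, then $\varepsilon(n')$ lies between two positive multiples of $n'/|\ln n'a^2|$, with constants independent of $V$. In particular, the convex function $e(n')=n'\varepsilon(n')$ has a bounded derivative near $n$.

Let $L_1\ge n^2$ be comparable to a fixed power of $n$, and suppose that $R_0\le1/L_1$ and $L\ge L_1^3$. We first show that the energy on the torus satisfies

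$$|E/N-\varepsilon|\lesssim1/L_1.\tag{A1}$$

We may assume that $L_1$ divides $L$. In a square cell of side $L_1$, take $0\le\chi\le1$ with bounded gradient. Let it vanish within distance 1 of the boundary and equal 1 beyond distance 2.

Consider a translation-invariant state of density $n$ and energy density $e_*$. Splitting $1=\chi^2+(1-\chi^2)$ for each particle [16] produces a mixture of Dirichlet states in the cell. Its reduced density matrices are the old ones multiplied by $\chi$ in each variable. Its particle number $N_1$ has mean $nL_1^2[1-O(1/L_1)]$, and its mean energy is at most $e_*L_1^2+O(nL_1)$.

Different cells do not interact. Tiling the plane shows that $N_1$ particles in a cell have energy at least $L_1^2e(N_1/L_1^2)$. Starting from the ground state of the torus, Jensen's inequality gives $E/N\ge\varepsilon-O(1/L_1)$.

For the converse, start from the ground state of an arbitrarily large torus with density $n(1+K/L_1)$, where $K$ is a large constant. Since $\varepsilon(n')\gtrsim L_1$ for $n'\ge nL_1$, the components with $N_1>nL_1^3$ carry a fraction $O(1/L_1)$ of the particles. Replace them by the vacuum, and fill the cells of our torus independently from the resulting mixture.

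The total particle number has mean at least $N(1+1/L_1)$ and variance $O(NnL_1^3)$. By Chebyshev's inequality it falls below $N$ with probability $O(L_1^5/L^2)=O(1/L_1)$. The mean energy is at most $N\varepsilon+O(N/L_1)$, and the ground state energy increases with the particle number. This proves Eq. (A1).

Next let $V$ and $V'$ have the same scattering length and ranges at most $b\le N^{-30}$. We show that their energies on the torus satisfy

$$|E-E'|\lesssim1.\tag{A2}$$

Let $\Psi\ge0$ be a ground state for $V$, and let $n_k$ be its $k$-particle density, normalized to $N!/(N-k)!$. In the Feynman-Kac formula for $\Psi=e^{-t(H-E_N)}\Psi$, drop all interactions involving the first $k$ particles. Take the $L^2$ norm in the other variables. With Jensen's inequality this gives a bound of Hoffmann-Ostenhof type [17],

$$n_k\le e^{2t(E_N-E_{N-k})}P_t^{\otimes k}n_k.\tag{A3}$$

Since $E_N\lesssim N$, the choice $t=1/N$ yields $n_k\lesssim N^{2k}$.

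The Feynman-Kac weight in $\langle\Psi,e^{-tH}\Psi\rangle$ is a product over pairs, $\prod(1-\xi_{ij})$, with $0\le\xi_{ij}\le1$. It differs from $1-\sum\xi_{ij}$ by at most the sum of the products of two different $\xi$. Such a product vanishes unless both pairs come within distance $b$.

For $t\ge b^2$, the starting points that allow this have expected volume $O(L^4t^2)$. Use $2\Psi(X_0)\Psi(X_t)\le\Psi(X_0)^2+\Psi(X_t)^2$ and time reversal. The total error is then $O(N^8L^4t^2)=O(N^{10}t^2)$. The same holds for $H'$ with the same $\Psi$.

The terms linear in $\xi$ involve only two-body semigroups, which are shown below to differ in norm by $O((b^2/t)^{1/4})$. Therefore

$$e^{-tE'}\ge e^{-tE}-O\big(N^{10}t^2+N^2(b^2/t)^{1/4}\big).$$

Taking $t=N^{-10}$, and then exchanging $V$ and $V'$, proves Eq. (A2).

For the two-body estimate, rescale so that $t=1$. The range is then at most $\beta=b/\sqrt t$. At fixed total momentum the relative Hamiltonian is $H_2=-2\Delta+V$ on a large torus, with periodic or antiperiodic conditions.

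Given $\|f\|_2=1$, let $\phi=(1-2\Delta)^{-1}f$, and let $(1-2\Delta)\Gamma=4\pi\delta$. Near the origin $\Gamma=-\ln r+\Gamma_0+o(1)$, with $\Gamma_0$ bounded. Put

$$\psi=\phi-c\Gamma,\qquad c=\phi(0)/(\Gamma_0-\ln a).$$

Near the origin $\psi=c\ln(r/a)+\psi_1$, where $\psi_1(0)=0$ and $\psi_1$ is bounded in $H^2$. Take a cutoff $\theta$ equal to 1 for $r\le\beta$ and to 0 for $r\ge2\beta$, with $|\nabla\theta|\lesssim1/\beta$. Define

$$\tilde\psi=\psi+c[\varphi^{(0)}-\ln(r/a)]-\theta\psi_1 .$$

This function equals $c\varphi^{(0)}$ on the support of $V$. In the sense of forms,

$$(H_2+1)\tilde\psi-f=2\Delta(\theta\psi_1)+\tilde\psi-\psi.$$

The embeddings of $H^2$ into $C^{1/2}$ and $W^{1,4}$ give $\|\theta\psi_1\|_{H^1}\lesssim\beta^{1/2}$. Also $|c|\lesssim1/|\ln a|$, and $0\le\varphi^{(0)}\le\ln(\beta/a)$ for $r\le\beta$, so $\|\tilde\psi-\psi\|_2\lesssim\beta^{1/2}$. Thus $\|(H_2+1)^{-1}f-\psi\|_2\lesssim\beta^{1/2}$.

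The function $\psi$ depends on $V$ only through $a$, so the two resolvents differ in norm by $O(\beta^{1/2})$. The same follows for the semigroups, because $e^{-H_2}$ is a smooth, hence operator Lipschitz, function of the resolvent.

Now take $L_1\simeq n^{M+2}$. For large $D$, Eqs. (A1) and (A2) on a torus of side about $L_1^3$ show that $V$ and $v$ have the same $\varepsilon$ up to $O(\lambda^{M+2})$. Applying Eq. (A1) to $v$ on the torus of Eq. (4) proves Eq. (5).

Finally, consider a fixed potential with a tail $O(r^{-2-\eta})$. After rescaling, $\int_{r>b}V\ln^2(r/a)$ is smaller than any power of $\lambda$. Cutting $V$ at $b$ therefore changes $\ln a$ negligibly, by the variational principle for $a$, and it can only lower $\varepsilon$. Conversely, localize the torus ground state of the cut potential to a single cell with $L_1=L$, and tile the plane with it. By Eq. (A3) its pair density is bounded by a power of $n$, so restoring the tail costs a negligible energy. Equation (3) follows for such potentials.

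## APPENDIX B

In this appendix the kernels are estimated and Eq. (12) is proved. Tile the torus by squares of side $\ell$, and let $B$ run over products of $m$ squares. Let $\langle\cdot\rangle_{X,r}$ be the average over the cube $X+[-r,r]^{2m}$. Define

$$\|Q\|_{(s)}=\frac{\ell^{2m}}{L^2}\sum_B\ \sup_{X\in B,\ 0<r\le\ell}\Big[\Big(\frac{r+b}{\ell}\Big)^2\langle|Q|^s\rangle_{X,r}\Big]^{1/s},\qquad s=1,2,\infty.$$

For $s=\infty$ the last factor is the supremum of $|Q|$ over the cube. By translation invariance, one may fix any one of the squares and replace $L^{-2}$ by $\ell^{-2}$.

A shift of the variables changes these norms by a bounded factor. Convolution with a measure therefore costs at most a constant times its total variation. Integrating out a variable does not increase $\|\cdot\|_{(1)}$. If $Q$ and $Q'$ share $c+1$ variables, the Schwarz inequality gives

$$\|QQ'\|_{(1)}\le\ell^{-2c}\|Q\|_{(2)}\|Q'\|_{(2)}.\tag{B1}$$

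Moreover, for $t\ge0$,

$$\|P_t^{\otimes m}Q\|_{(s)}\lesssim\Big(1+\frac{\ell^2}{t+b^2}\Big)^{1-1/s}\|Q\|_{(1)}.\tag{B2}$$

For $s=\infty$, bound the heat kernel by a multiple of $P_{2t}$ composed with the average over a cube with $r=\min(\sqrt t,\ell)$. For $s=2$, use $\|\cdot\|_{(2)}^2\le\|\cdot\|_{(1)}\|\cdot\|_{(\infty)}$.

Write $e^{-t\omega}=P_{t/2}M_t$. The convolution kernel of $M_t$ satisfies

$$\|M_t\|_1\lesssim1,\qquad\|\nabla M_t\|_1\lesssim\beta(t)\equiv\min(t^{-1/2},t^{-1},L^2t^{-3}).\tag{B3}$$

Indeed, $\omega-p^2/2$ is comparable to $|p|+p^2$, and $|\partial^\kappa\omega|\lesssim|p|^{-|\kappa|}\omega$ uniformly in $b$. A multiplier $f$ supported in a dyadic shell has a kernel with $L^1$ norm $\lesssim\max_{|\kappa|\le2}\sup|p|^{|\kappa|}|\partial^\kappa f|$. Sum this over the shells; for $M_t$ itself, first subtract a Gaussian of width $\min(t^{-1/2},t^{-1})$. Periodization does not increase the $L^1$ norm. The entry $L^2t^{-3}$ follows by summing the Fourier series over $p\ne0$.

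From $w=\int_0^\infty e^{-t\omega}P_t(h_b-L^{-2})\,dt$ we also obtain

$$\|\nabla w\|_1+\|\nabla^2w\|_1=\tilde O(1).\tag{B4}$$

Let a superscript $(j)$ indicate the variable on which an operator acts, and put $D_J=\prod_{j\in J}(1-P^{(j)})$. Call $Q$ *admissible of order $k$* if it is a finite sum of kernels, each of which has a variable $j_0$ such that

$$\|D_JQ\|_{(1)}=\tilde O(\ell^{|J|-3k})\qquad\text{for all }J\not\ni j_0.\tag{B5}$$

Let $A$ stand for either $\nabla P$ or $(1-P)/\ell$. We claim that every kernel multiplying $\lambda^kI_m$ in the last term of Eq. (7) is admissible of order $k$, and that

$$\|D_J\nabla_1K_{mk}\|_{(2)}+\|D_JA^{(1)}K_{mk}\|_{(\infty)}=\tilde O(\ell^{|J|-3k})\qquad\text{for all }J\not\ni1.\tag{B6}$$

The proof is by induction. Suppose that $Q_{mk}$ is admissible. Since $\|(1-P)f\|_1\lesssim\ell\|\nabla f\|_1$, we have $\|AM_t\|_1\lesssim\min(\beta,1/\ell)$. If $j_0\notin J$, Eqs. (10), (B2) and (B3) bound the left-hand side of Eq. (B6) by a constant times $\|D_JQ_{mk}\|_{(1)}\int_0^\infty\tau\,dt$, where

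$$\tau(t)=\beta(t)\Big(1+\frac{\ell}{\sqrt t+b}\Big)+\min\Big(\beta(t),\frac1\ell\Big)\Big(1+\frac{\ell^2}{t+b^2}\Big).$$

This integral is $\tilde O(1)$.

If $j_0\in J$, let $1-P^{(j_0)}$ act on $M_t^{(j_0)}$ and use Eq. (B5) for $J\setminus\{j_0\}$. The missing power of $\ell$ is supplied by $\int\tau\min(1,\ell/\sqrt t)\,dt=\tilde O(\ell)$.

The same argument starts the induction at $K_{20}$. One uses the above formula for $w$, with $P_t$ acting on $x_2$ and $j_0=2$. Only the bound $\|h_b\|_{(1)}\lesssim1$ is needed.

Conversely, consider a product in Eq. (8), and take $j_0=1$. For an unshared variable, $1-P$ acts on one factor and Eq. (B6) applies. For each of the $c$ other shared variables, we discard $1-P$ as a bounded operator and lose one power of $\ell$. With Eq. (B1), the total loss is at most $\ell^{-3c}$, and the order $k$ increases by $c$. Integrating out variables preserves the bound; if $x_1$ is integrated out, any $j_0$ will do. The induction is complete.

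It remains to evaluate $I_m(Q)$ on a configuration with $\|P\sigma\|_\infty\le2\ell$. By inclusion and exclusion, $:\!\sigma^m\!:$ is a linear combination of terms indexed by the partitions of the variables. A singleton carries $\sigma$. A block of $r\ge2$ variables carries $\lambda^{r-1}\rho$ on its diagonal.

Each square has $|\sigma|$-mass $O(\ell^2)$ and $|P\sigma|$-mass $O(\ell^3)$. A block has mass $O(\lambda^{r-1}\ell^2)=O(\ell^{3r})$ per square, since $\lambda\le\ell^4$. For each singleton write $\sigma=P\sigma+(1-P)\sigma$ and move $1-P$ onto the kernel. This gives

$$|I_m(Q)|\lesssim L^2\sum_J\ell^{m-|J|}\|D_JQ\|_{(\infty)}.\tag{B7}$$

For admissible $Q$, Eq. (B2) at $t=0$ now yields

$$\lambda^kI_m(Q)=\tilde O(L^2b^{-2}\ell^{m+k-1}).$$

The loss $b^{-2}$ does not depend on the degree. If the recursion is stopped at degree $\nu$, the finitely many terms of higher degree have $m+k>\nu/2$. They are $O(L^2\lambda^{M+1})$ for large $\nu$.

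The kernels do not depend on $\ell$, and the induction also holds with $\ell\simeq1$. This gives $e_k=\tilde O(1)$ and $\bar Q_{mk}=\tilde O(L^{2-2m})$. Only partitions without singletons contribute to $I_m(1)$, so $I_m(1)=O(L^m)$. The uncancelled mean values, including that of $h_b$, thus contribute $\tilde O(1)$ to $\lambda E_{\rm loc}$. Dividing by $\lambda N=L^2$ proves Eq. (12).

Appendix D needs two further bounds. As a function of $x_i$, $I_m(K)$ equals a constant plus $m\lambda I_{m-1}(K(x_i,\cdot))$, formed with the other particles. Apply the argument for Eq. (B7) with the first square fixed. By Eq. (B6), $K_{mk}$ contributes $\tilde O(\ell^{m+k-1})$ to $A^{(i)}W$. Since $\nabla Pw(0)=0$, we find on $\mathcal G$

$$W-P^{(i)}W=\tilde O(\ell^2),\qquad\nabla_iP^{(i)}W=\xi(x_i)+\tilde O(\ell^2),\qquad\xi\equiv\nabla w*P\sigma.\tag{B8}$$

By Eq. (B4), both $\xi$ and $\nabla\xi$ are $\tilde O(\ell)$.

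## APPENDIX C

Here we show that the ground state of the gas (4) lies in $\mathcal G$ with overwhelming probability, and deduce the lower bound in Eq. (13). We use repeatedly that the bosonic ground state is also the ground state among all wave functions.

Put $\delta=\lambda^{1/4}$, and add to $H$ an arbitrary external field $\zeta$ with $|\zeta|\le\delta$. Let $\Psi>0$ be the ground state, $\langle\cdot\rangle$ its average, and $U=\sum_{j\ge2}v(x_1-x_j)$.

Adding a particle with a constant wave function gives $E_N\le E_{N-1}+1+\delta$. For real Lipschitz $f$ one has $\langle f\Psi,(H-E_N)f\Psi\rangle=\langle|\nabla f|^2\rangle$. Bounding the Hamiltonian of particles $2,\dots,N$ below by $E_{N-1}$, we get

$$\|\nabla_1(f\Psi)\|^2+\langle f^2U\rangle\le\langle(1+2\delta)f^2+|\nabla f|^2\rangle.\tag{C1}$$

First we prove the pointwise bounds

$$n_k\lesssim n^k,\qquad k\le3.\tag{C2}$$

Tile the torus by squares $B$ of side about $\delta$. For $y\in B$ and any real $\phi$,

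$$\int_B\phi^2\lesssim\delta^2\Big[|\ln b|\int_B|\nabla\phi|^2+n\int_Bv(x-y)\phi^2\,dx\Big].$$

To see this, compare the mean of $\phi$ over $B$ with its mean under the weight $v(x-y)$, whose mass in $B$ is at least $\lambda/4$. The Neumann Green function is logarithmic, so the squared difference of the means is $\lesssim|\ln b|\int_B|\nabla\phi|^2$. The Poincaré inequality gives the rest.

Call a particle *crowded* if its square contains at least $Kn\delta^2$ others. Average the last inequality over their positions $y$ and use Eq. (C1). For small $\lambda$,

$$\langle f^2\,\mathbf 1_{\{1\text{ crowded}\}}\rangle\lesssim K^{-1}\langle f^2+|\nabla f|^2\rangle.$$

Take $f^2=\theta(x_1)\mathcal N^k$ with $k\le2$, where $\theta=e^{-|x-x_0|}$ and $\mathcal N=\sum_i\theta(x_i)$. Then $|\nabla f|\lesssim f$. For a large constant $K$, the left-hand side is therefore at most $\langle f^2\rangle/2$.

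The uncrowded particles contribute $O(n)$ to $\mathcal N$. Summing over the particles thus gives $\langle\mathcal N^{k+1}\rangle\lesssim n\langle\mathcal N^k\rangle$. Equation (A3) at $t=1$, with a bounded extra factor from $\zeta$, now proves Eq. (C2).

Second, we smooth the interaction. Let $R=\delta^{-1/3}$, so that $\delta R^2=1/R$. Put

$$\chi=e^{-|x_1-x_0|/R},\qquad\tilde\rho=h_\delta*\rho,\qquad\eta=h_\delta*h_\delta.$$

By Eqs. (C1) and (C2), $\mathcal T\equiv L^2\|\nabla_1(\chi\Psi)\|^2\lesssim R^2$.

Write $h_b-\eta={\rm div}\,\mathbf z$, where the radial field $\mathbf z$ is supported in $r\le2\delta$ and is $O(1/(r+b))$. Integrate by parts in $x_1$ and use Eq. (C2). Replacing $h_b$ by $\eta$ then changes $L^2\langle\chi^2U\rangle$ by at most a constant times

$$\mathcal T^{1/2}R\,(\|\mathbf z\|_1^2+\lambda\|\mathbf z\|_2^2)^{1/2}\lesssim\delta R^2.$$

Moving the weight $\chi^2$ by $O(\delta)$ and adding the terms $i=j$ cost no more. Hence, uniformly in $x_0$,

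$$L^2\langle\chi^2U\rangle=\Big\langle\int\chi^2\tilde\rho^2\Big\rangle+O(1/R).\tag{C3}$$

Third, we translate one particle. Let a subscript $y$ denote the shift $x_1\to x_1+y$, and put $\mathcal U=U+\zeta(x_1)$. The operator $H'=(H+H_y)/2-E_N$ is nonnegative, and

$$H'(\Psi_y-\Psi)=-\tfrac12(\mathcal U_y-\mathcal U)(\Psi_y+\Psi).$$

Its expectation in $\chi(\Psi_y-\Psi)$ gives

$$\frac12\int\chi^2(\mathcal U_y-\mathcal U)(\Psi_y^2-\Psi^2)\le\int|\nabla\chi|^2(\Psi_y-\Psi)^2.\tag{C4}$$

This is a many-body, finite-difference analogue of the stability inequality of Sternberg and Zumbrun [18].

Multiply Eq. (C4) by $L^2$ and average it over shifts $y'$ with the weight $\eta(y'-y)$. The two positive terms containing $U$ are given by Eq. (C3). The two negative terms contain $h_b*\eta$, which is within $O(\delta)$ of $\eta$ in $L^1$, so they are handled by Eq. (C2). The field $\zeta$ contributes $O(\delta R^2)$. Thus

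$$\Big\langle\int\chi^2[\tilde\rho(x+y)-\tilde\rho(x)]^2dx\Big\rangle\lesssim\frac1R+\frac{L^2}{R^2}\sup_{|y'-y|\le2\delta}\int\chi^2(\Psi_{y'}-\Psi)^2.\tag{C5}$$

By Eq. (C2) the right-hand side is $O(1)$. Averaging $y$ over the torus and using Jensen's inequality, we get

$$\Big\langle\int\chi^2(\tilde\rho-1)^2\Big\rangle\lesssim1.\tag{C6}$$

Now use Eq. (C1) with $f=\chi$, together with Eq. (C3):

$$\mathcal T\le\Big\langle\int\chi^2\tilde\rho(1-\tilde\rho)\Big\rangle+O(1)\le\Big\langle\int\chi^2(1-\tilde\rho)\Big\rangle+O(1)\lesssim R.$$

The last step follows from Eq. (C6) and the Schwarz inequality. It follows that $L^2\int\chi^2|\nabla_1\Psi|^2\lesssim R$. For $|y|\le r\equiv R^{1/4}$, the right-hand side of Eq. (C5) is therefore $O(r^2/R)$.

Write $\tilde\rho(x)-1=[\tilde\rho(x)-\tilde\rho(x+y)]+[\tilde\rho(x+y)-1]$ and average over $|y|\le r$. Equations (C5) and (C6) give

$$\Big\langle\int_{|x-x_0|\le1}(\tilde\rho-1)^2\Big\rangle\lesssim\frac{r^2}{R}+\frac1{r^2}\lesssim\lambda^{1/24}.$$

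Let $Y=P\sigma(x_0)$. The last bound and Eq. (C2) imply

$$|\langle Y\rangle|\lesssim(\lambda^{1/48}+\delta)/\ell\lesssim\ell^2.\tag{C7}$$

Finally, we pass from the mean to the tails. For $|t|\le1$, adding $tY$ to $H$ amounts to a constant and an allowed field $\zeta$. The Hellmann-Feynman theorem and Eq. (C7) then give $H\mp Y\ge E-C\ell^2$, where $H$ now has no external field.

Apply this inequality to $e^{\pm sY/2}\Psi$, with $0\le s\le\lambda^{-1/4}$. The kernel $\phi\ge0$ of $P$ obeys $|\nabla\phi|^2\lesssim\ell^{-4}\phi$, so $|\nabla Y|^2\lesssim\lambda\ell^{-4}(1+Y)$. Since $s^2\lambda\ell^{-4}\le\ell^2$, we obtain

$$\langle\pm Ye^{\pm sY}\rangle\le C\ell^2\langle e^{\pm sY}\rangle,\qquad\text{and hence}\qquad\langle e^{\pm sY}\rangle\le e^{Cs\ell^2}.$$

Thus $|Y|>\ell/4$ has probability at most $2\exp(-\lambda^{-1/4}\ell/8)$.

Both $L$ and the Lipschitz constant of $P\sigma$ are bounded by powers of $1/\lambda$. A union bound over a grid shows that $\|P\sigma\|_\infty>\ell/2$ has probability smaller than any power of $\lambda$.

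Let $f$ be the piecewise linear function of $\|P\sigma\|_\infty$ that equals 1 below $\ell/2$ and 0 above $\ell$. The normalized state $f\Psi$ is supported in $\mathcal G$ and has energy at most $E+1$. The identity

$$\langle\psi,H\psi\rangle=\int E_{\rm loc}\psi^2+\int e^{-2W}|\nabla(e^W\psi)|^2\tag{C8}$$

then proves the lower bound in Eq. (13).

## APPENDIX D

It remains to prove the upper bound in Eq. (13), by restricting $e^{-W}$ to $\mathcal G$ at a bounded cost. Put $a_i=\exp[2(W-P^{(i)}W)]$ and

$$\mathcal L=\sum_ia_i\big(\Delta_i-2\nabla_iP^{(i)}W\cdot\nabla_i\big).$$

Integration by parts gives

$$\int f\,(\mathcal LZ)\,e^{-2W}=-\int\sum_ia_i\nabla_if\cdot\nabla_iZ\;e^{-2W}.\tag{D1}$$

Let $s_t=e^{-t\omega}P\sigma$. Then $s_t(x)=\int P\phi\,d\sigma$, where $\phi$ is the kernel of $e^{-t\omega}$ centred at $x$. On $\mathcal G$, Eq. (B3) gives

$$\int|\nabla P\phi|\,d\rho\lesssim\beta(t),\qquad\int|\Delta P\phi|\,d\rho\lesssim\frac{\beta(t)}{\sqrt t+\ell}.$$

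By Eq. (B8), $\mathcal Ls_t(x)$ equals $\int(\Delta P\phi-2\xi\cdot\nabla P\phi)\,d\rho$, up to $\tilde O(\ell^2)$ times the sum of these two bounds.

Substitute $\rho=1+\sigma$. By Eq. (9), the part linear in $\sigma$ is

$$\partial_ts_t(x)-2\int(P\sigma)\,\Delta w*(1-P)\phi .$$

Its second term is $\tilde O(\ell^2)\beta(t)$ by Eq. (B4).

In the quadratic part, write $\xi\cdot P\nabla\phi=P(\xi\cdot\nabla\phi)+[\xi,P]\cdot\nabla\phi$. The two terms contribute at most constants times $\ell\|\xi\|_\infty\beta$ and $\ell\|\nabla\xi\|_\infty\beta$. Therefore, on $\mathcal G$,

$$\int_0^\infty\|\mathcal Ls_t-\partial_ts_t\|_\infty\,dt=\tilde O(\ell^2),\qquad\sum_i|\nabla_is_t(x)|^2\lesssim\lambda\ell^{-3}\beta(t)\le\ell^4\beta(t).\tag{D2}$$

For a large fixed even integer $q$, define

$$Z=\int_0^\infty\|s_t\|_q^q\,dt,\qquad y=\|s_0\|_q,\qquad z=\ell^{3q/2}.$$

Since $s_0$ has mean zero, Eq. (B3) and the Fourier series give $\|s_t\|_q\lesssim y\min(1,L^2/t^2)$. Hence $Z\lesssim Ly^q$.

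For every configuration, $s_t(x)$ is Lipschitz in $(t,x)$, with a constant bounded by a power of $1/\lambda$. Outside $\mathcal G$ this implies $Z\ge\lambda^{C'}(\ell/2)^q$, with $C'$ independent of $q$. For large $q$, the set $\{Z\le z\}$ therefore lies in $\mathcal G$. We also take $q$ so large that $L^{2/q}\le\ell^{-1/8}$.

On this set, Eq. (D2) and Hölder's inequality give

$$\mathcal LZ\le-y^q+\tilde O\big(y^{q-1}\ell^{15/8}+y^{q-2}\ell^{15/4}\big).$$

If $y\ge\ell^{7/4}$, then $\mathcal LZ\le0$. If $y<\ell^{7/4}$, then $\mathcal LZ\le z$ and $Z\le z/2$. With $f=\max(1-Z/z,0)$, both cases give $\mathcal LZ\le2zf$ on the support of $f$. By Eq. (D1),

$$\int\sum_ia_i|\nabla_if|^2e^{-2W}=\frac1z\int f\,(\mathcal LZ)\,e^{-2W}\le2\int f^2e^{-2W}.$$

On $\mathcal G$, Eq. (B8) gives $a_i\ge2/3$. The function $f$ does not vanish identically: placing one particle in each of $N$ cells of equal area and diameter $O(\sqrt\lambda)$ gives $\|s_0\|_\infty\lesssim\sqrt\lambda/\ell$, so that $y<\ell^{7/4}$. Equation (C8) with the symmetric trial function $\psi=fe^{-W}$ now gives $E\le\sup_{\mathcal G}E_{\rm loc}+3$.

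---

[1] Z. Hadzibabic *et al.*, Nature **441**, 1118 (2006); T. Yefsah *et al.*, Phys. Rev. Lett. **107**, 130401 (2011).

[2] P. C. Hohenberg, Phys. Rev. **158**, 383 (1967).

[3] A. Yu. Cherny and A. A. Shanenko, Phys. Rev. E **64**, 027105 (2001).

[4] M. Schick, Phys. Rev. A **3**, 1067 (1971).

[5] E. H. Lieb and J. Yngvason, J. Stat. Phys. **103**, 509 (2001).

[6] V. N. Popov, Theor. Math. Phys. **11**, 565 (1972).

[7] S. Fournais, T. Girardot, L. Junge, L. Morin, and M. Olivieri, Commun. Math. Phys. **405**, 59 (2024); arXiv:2206.11100.

[8] C. Mora and Y. Castin, Phys. Rev. Lett. **102**, 180404 (2009).

[9] V. Pastukhov, J. Low Temp. Phys. **194**, 197 (2019); arXiv:1803.05242.

[10] F. Haberberger and L. Junge, arXiv:2604.10270.

[11] L. Boßmann, S. Petrat, and R. Seiringer, Forum Math. Sigma **9**, e28 (2021).

[12] D. Ruelle, *Statistical Mechanics: Rigorous Results* (Benjamin, New York, 1969); D. W. Robinson, *The Thermodynamic Pressure in Quantum Statistical Mechanics* (Springer, Berlin, 1971).

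[13] F. J. Dyson, Phys. Rev. **106**, 20 (1957).

[14] N. N. Bogoliubov and D. N. Zubarev, Sov. Phys. JETP **1**, 83 (1955); E. Feenberg, *Theory of Quantum Fluids* (Academic, New York, 1969).

[15] D. Surgailis, Probab. Math. Statist. **3**, 217 (1984).

[16] M. Lewin, J. Funct. Anal. **260**, 3535 (2011).

[17] M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, Phys. Rev. A **16**, 1782 (1977).

[18] P. Sternberg and K. Zumbrun, J. Reine Angew. Math. **503**, 63 (1998).
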